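\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,enumerate}
\usepackage[textwidth=430pt,hmarginratio=1:1]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\step}[1]{\smallskip\noindent Step #1.}

\title{Tumor growth with nutrients: fingering and its threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a fingering instability for the Hele-Shaw model of a tumor patch that consumes a diffusing nutrient. Suppose that the ambient nutrient level $c$ is below the saturation density $1$. For small diffusion $D$, the dynamics on the time scale $1/D$ is governed by the supercooled Stefan problem. Unless the limit shape for $D=0$ is an ellipsoid, a fixed volume of healthy tissue then survives near the initial patch, while the convex hull of the tumor grows to contain a ball of radius of order $D^{-1/2}$. For every fixed $D>0$ and every initial patch, a generic perturbation of the nutrient leaves healthy tissue arbitrarily deep inside the convex hull. For constant $c>1$, on the other hand, every patch becomes round for every $D>0$.

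\medskip
\noindent\textbf{MSC2020}: 35R35 (primary), 35B36, 35B40, 35Q92.
\end{abstract}

\section{Introduction}

We study the following model of a tumor that feeds on a diffusing nutrient, posed in $\R^d\times[0,\infty)$ with $d\ge2$:
\begin{equation}\label{model}
\begin{cases}
\partial_t\rho-\operatorname{div}(\rho\nabla p)=n\rho,\qquad 0\le\rho\le1,\quad p\ge0,\quad p(1-\rho)=0,\\
\partial_tn-D\Delta n=-\rho n,\qquad n\to c>0\ \text{ as }|x|\to\infty .
\end{cases}
\end{equation}
Here $\rho$ is the cell density, $n$ is the nutrient, and the pressure $p$ enforces the bound $\rho\le1$; see \cite{MRS,PQV}. If $\rho$ starts as a characteristic function, it remains the characteristic function of an expanding set $\Omega_t$, the \emph{tumor patch}.

\medskip

In simulations with $D>0$ the patch breaks up into fingers separated by deep fjords \cite{Kit,MRS,KL}. The usual explanation goes back to Mullins and Sekerka \cite{MS}: a tip collects more nutrient than a valley. The rigorous results on \eqref{model}, however, point toward regularity. Jacobs, Kim and Tong \cite{JKT} showed that the flow with $D=0$ is regularizing. Kim and Lelmi \cite{KL} proved that on bounded time intervals the boundary of the patch converges, as $D\to0$, to the smooth boundary for $D=0$. They conjectured that fingers take a long time to appear when $D$ is small, and left open how diffusion produces them. For $D>0$, the free boundary at finite times is described in \cite{CJK,CKM}. The second of these papers also proves that $|\Omega_t|$ grows at least like $t^{d/2}$, and lists the large-time shape of the patch as an open problem. For related models there are linearized stability analyses \cite{MvS,FTXZ,FZZ} and bifurcating traveling waves \cite{FHLZ}. To our knowledge, no solution of \eqref{model} has been shown to grow fingers.

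\medskip

We prove that fingers do form when $c<1$. By this we mean that healthy tissue is left near the initial tumor, at a distance from it that is negligible compared with the inradius of the convex hull of $\Omega_t$. For small $D$ this happens for every convex initial patch other than an ellipsoid, and it takes a long time, as conjectured in \cite{KL} (Theorem~\ref{thm:small}). For fixed $D$ it happens for every initial patch and generic nutrient (Theorem~\ref{thm:generic}). For constant $c>1$ the limit shape is a ball (Theorem~\ref{thm:round}).

\medskip

Several questions remain. We do not decide whether the healthy regions stay connected to infinity or are sealed off as cavities, nor whether they survive forever. We do not know whether, for fixed $D$, the nutrient can be kept constant and only a ball perturbed by an arbitrarily small amount. The large-time shape for $c=1$ and the effect of cell death are not treated.

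\medskip

Our main estimate, Proposition~\ref{prop:pressure}, says that for $c<1$ the time integral of the pressure grows only like $D\sqrt t$, however irregular the patch is. This is negligible compared with $Dt$, the size of the time integral of $Dn$. At large scales the tumor therefore grows like a crystal in a supercooled melt. We then use two ideas from the theory of Hele-Shaw flow. One is the observation of DiBenedetto and Friedman \cite{DF} and Howison \cite{How} that only ellipsoidal bubbles can grow to fill space. The other is Richardson's conservation of harmonic moments \cite{Ric}. For \eqref{model} both hold only up to errors caused by the pressure, and the proposition controls these errors.

\medskip

Section~\ref{sec:main} states the results, Section~\ref{sec:prelim} collects basic facts on weak solutions, and Section~\ref{sec:proofs} contains the proofs.

\section{Main results}\label{sec:main}

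Throughout, $\rho_0=\chi_{\Omega_0}$, where $\Omega_0$ is an open set of finite perimeter with $0\in\Omega_0\subset B_{R_0}$. The initial nutrient $n_0$ is bounded and Lipschitz, with positive infimum.

\medskip

\textbf{Notation}. For the weak solution $(\rho,p,n)$ of \eqref{model} we set
\[
w=\int_0^tp\,ds,\qquad N=\int_0^tn\,ds,\qquad \eta=\int_0^t\rho n\,ds,\qquad \Phi=w+DN,
\]
and $\Omega_t=\{w(\cdot,t)>0\}$ for $t>0$. The constant $C$ may change from line to line.

\medskip

Let $n_0\equiv c<1$. For $D=0$ the patch converges as $t\to\infty$ to a bounded open set $\Omega^*\supset\Omega_0$ \cite[Theorem 2.5]{JKT}. It is given by the compactly supported solution of the obstacle problem
\begin{equation}\label{W}
W\ge0,\qquad \Delta W=(1-c)\chi_{\Omega^*}-\rho_0,\qquad \Omega^*=\{W>0\}.
\end{equation}

\begin{theorem}[Fingering for small diffusion]\label{thm:small}
Let $n_0\equiv c\in(0,1)$.
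\begin{enumerate}[(i)]
\item Suppose that $t_D\to\infty$ and $\sqrt D\,t_D\to0$ as $D\to0$. Then, for small $D$, the set $\Omega_{t_D}$ contains any given compact subset of $\Omega^*$ and lies in any given neighborhood of $\overline{\Omega^*}$.
\item Every sequence $D\to0$ has a subsequence along which $\rho(x,s/D)\to\chi(x,s)$ weakly-$*$ and $n(x,s/D)\to\theta(x,s)$ in $L^1_{loc}$. The limit is a weak solution of the supercooled Stefan problem: $\chi\in[0,1]$ is nondecreasing in $s$, $\theta\ge0$, and
\[
\partial_s(\chi+\theta)=\Delta\theta,\qquad\chi\theta=0,\qquad(\chi+\theta)|_{s=0}=\chi_{\Omega^*}+c(1-\chi_{\Omega^*}).
\]
\item Suppose that $\Omega^*$ is not an ellipsoid up to a null set. Then there are $\delta>0$ and $L<\infty$ such that for all $D\le\delta$
\[
|B_L\setminus\Omega_t|\ge\delta\quad\text{and}\quad B_{\delta\sqrt{Dt}}\subset\conv\Omega_t\qquad\text{whenever }\ \frac LD\le t\le\frac{\delta}{D^2}.
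\]
\end{enumerate}
\end{theorem}

\begin{remark}
If $\Omega^*$ is an ellipsoid $E$, then by \eqref{W} the densities $\rho_0$ and $(1-c)\chi_E$ have the same harmonic moments. So (iii) applies as soon as $\Omega_0$ has a nonzero odd harmonic moment about its barycenter. An example is the planar set $\{r<1+\eps\cos3\vartheta\}$, for any $\eps\in(0,1)$.

It also applies to every convex $\Omega_0$ that is not an ellipsoid. Indeed, by MacLaurin's theorem, $(1-c)\chi_E$ has the exterior potential of a confocal ellipsoid with density one. This ellipsoid has the same barycenter as $\Omega_0$, and two domains that are star-shaped about a common point and have the same exterior potential coincide \cite{Nov}.

In (ii) we allow $0<\chi<1$; compare the notion of solution in \cite{CKK}.
\end{remark}

Next we fix $D>0$. Let $m\ge1$ and $0<\gamma\le1/40$, and let $X$ be the completion of $C_c^\infty(\R^d)$ in the norm
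\[
\|\varphi\|_X=\sum_{|\alpha|\le m}\sup_x\,(1+|x|)^{\gamma+|\alpha|}|\partial^\alpha\varphi(x)|.
\]

\begin{theorem}[Generic fingering]\label{thm:generic}
Fix $D>0$, $c\in(0,1)$ and $\Omega_0$. There is a dense $G_\delta$ subset of the open set $\mathcal U=\{\varphi\in X:0<c+\varphi<1\}$ on which the solution with $n_0=c+\varphi$ has the following properties.
\begin{enumerate}[(i)]
\item For some $\delta>0$, $B_{\delta\sqrt t}\subset\conv\Omega_t$ for all large $t$.
\item For every $\eps>0$ there are arbitrarily large times $t$ with $|B_{\eps\sqrt t}\setminus\Omega_t|>0$.
\end{enumerate}
\end{theorem}

In particular, radial solutions are unstable for every $D>0$. Above the level $c=1$ the behavior is the opposite.

\begin{theorem}[Round limit shape]\label{thm:round}
Let $D>0$ and $n_0\equiv c>1$, and put $\varrho(t)=e^{(c-1)t/d}$. There is $a>0$ such that for every $\eps>0$ and all large $t$
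\[
B_{(a-\eps)\varrho(t)}\subset\Omega_t\subset B_{(a+\eps)\varrho(t)}.
\]
\end{theorem}

The first two theorems rest on the following estimate, which needs no regularity of the patch.

\begin{proposition}[Pressure estimate]\label{prop:pressure}
Let $n_0\le\bar c<1$. There is $C=C(d,\bar c)$ such that, with $t_0=C\log(2+R_0^2/D)$,
\begin{equation}\label{psup}
p(\cdot,t)\le\frac D{1-\bar c}\qquad\text{for a.e. }t\ge t_0.
\end{equation}
Moreover, if $t\ge s\ge t_0$ and $\Omega_s\subset B_R$, then
\begin{equation}\label{wsup}
w(\cdot,t)-w(\cdot,s)\le C\big(D\sqrt{t-s}+\sqrt D\,R\big).
\end{equation}
\end{proposition}

\section{Preliminaries}\label{sec:prelim}

\subsection{Weak solutions}
There is a unique weak solution of \eqref{model} \cite[Theorem 2.2]{JKT}, \cite[Theorem 3.3]{KL}. We use the following facts from these papers and from \cite[Section 2]{CJK}. The density is nondecreasing in time, $\rho(t)=\chi_{\Omega_t}$ a.e., and $\Omega_0\subset\Omega_t\subset B_{R_0\exp(t\|n_0\|_\infty/d)}$. The nutrient is continuous and $0<n\le\sup n_0$. The pressure is bounded on bounded time intervals, and $w$ is continuous. Integration in time gives
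\begin{equation}\label{int}
\Delta w=\rho-\rho_0-\eta,\qquad D\Delta N=\eta+n-n_0,\qquad\Delta\Phi=\rho+n-\rho_0-n_0.
\end{equation}

The spaces $H_t=\{\xi\in H^1(\R^d):\xi(1-\rho(t))=0\text{ a.e.}\}$ are closed, increasing in $t$, and stable under truncation. For a.e.\ $t$ we have $p(t)\in H_t$ and
\begin{equation}\label{peq}
\int\nabla p(t)\cdot\nabla\xi=\int n(t)\,\xi\qquad\text{for all }\xi\in H_t;
\end{equation}
compare \cite[Proposition 2.3]{KL}. To see this, test the equation for $w(t+h)-w(t)$ with $\xi$, divide by $h$, and let $h\downarrow0$.

We may restart the solution at any time $s$. The increments of $w,N,\eta$ after time $s$ satisfy \eqref{int} with $(\rho(s),n(s))$ in place of $(\rho_0,n_0)$. Also, $(\rho,p/D,n)(\sqrt D\,x,t)$ solves \eqref{model} with diffusion $1$.

If $n_0\le1$, then $\Phi\ge0$ and $|\Delta\Phi|\le2$. Harnack's inequality then gives
\begin{equation}\label{harnack}
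\sup_{B_r}\Phi(\cdot,t)\le C\big(\Phi(0,t)+r^2\big).
\end{equation}

Finally, we use the classification of global solutions of the obstacle problem: \emph{if $u\ge0$ solves $\Delta u=\chi_{\{u>0\}}$ in $\R^d$ and $\{u=0\}$ has finite positive measure, then $\{u=0\}$ is an ellipsoid.} Indeed, $u$ is convex \cite{Caf}, so this set is compact with nonempty interior, and \cite{FS} applies.

\subsection{Elementary estimates}

\begin{lemma}\label{lem:elem}
The following statements hold.
\begin{enumerate}[(a)]
\item For all $x,t,r$ we have $\fint_{B_r(x)}\big(w(t)+r^2\eta(t)\big)\le C\big(w(x,t)+r^2\big)$.
\item If $n_0\le1$ and $\rho(s)=1$ a.e.\ in $B_r(x)$, then $n(x,t)\le e^{-(t-s)}+Ce^{-r/(2\sqrt D)}$ for $t\ge s$.
\item Let $h=1/(2\max(1,\|n_0\|_\infty))$, $s\le t$ and $K\supset\Omega_s$. Suppose that $w(\sigma')-w(\sigma)\le\lambda$ outside $K$ whenever $s\le\sigma\le\sigma'\le\min(t,\sigma+h)$. Then every point of $\Omega_t$ is within distance $C(1+t-s)\sqrt\lambda$ of $K$, where $C=C(d,h)$.
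\item If $c_0\le n_0\le1$, there is $\kappa=\kappa(d,c_0)>0$ such that $\Phi(0,t)\le\kappa^2Dt$ implies $B_{\kappa\sqrt{Dt}}\subset\conv\Omega_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use $w\ge0$ and $\Delta w\le1-\eta$ in the formula
\begin{equation}\label{mean}
\fint_{\partial B_r(x)}w-w(x)=\frac1d\int_0^r\sigma\fint_{B_\sigma(x)}\Delta w\,d\sigma
\end{equation}
for radii up to $2r$.

(b) Let $\omega(|y|)$ be the radial solution of $\Delta\omega=\omega$ with $\omega(0)=1$. It is the spherical mean of $\cosh y_1$, so $\omega(r)\ge e^{r/2}/C$. In $B_r(x)\times(s,\infty)$, compare $n$ with $e^{-(t-s)}+\omega(|y-x|/\sqrt D)/\omega(r/\sqrt D)$.

(c) Suppose that $\Omega_\sigma$ is within distance $\ell$ of $K$, and that $x\in\Omega_{\sigma'}$ is at distance $\ell+r$ from $K$, with $r>0$. The ball $B_r(x)$ misses both $K$ and $\Omega_\sigma$. In this ball, $u=w(\sigma')-w(\sigma)$ satisfies $\Delta u\ge1/2$ wherever $u>0$, and $u(x)>0$. The maximum principle for $u-|\cdot-x|^2/(4d)$ gives $r^2/(4d)\le\lambda$. Now iterate in steps of length $h$.

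(d) Put $\ell=\sqrt{Dt}$. If the conclusion fails, then $\Omega_t\subset\{x\cdot e<\kappa\ell\}$ for some unit vector $e$. Up to time $t$, $n$ is caloric in the complementary half-space. Hence $n(z,s)\ge c_0\operatorname{erf}(\kappa/2)\ge c_0\kappa/4$ at $z=2\kappa\ell e$ for all $s\le t$. Thus $\Phi(z,t)\ge c_0\kappa\ell^2/4$, while \eqref{harnack} gives $\Phi(z,t)\le C\kappa^2\ell^2$. This is impossible for small $\kappa$.
\end{proof}

The next lemma is a variant of the $L^1$ stability estimates in \cite{JKT}.

\begin{lemma}\label{lem:stab}
Let $D=1$. Consider two solutions with the same $\Omega_0$ and with initial nutrients $n_0$ and $n_0'=n_0+\psi$. Set $E(t)=\int_0^t\|\rho'n'-\rho n\|_{L^1}ds$. At time $t$, each of $\rho'-\rho$, $\eta'-\eta$ and $n'-n-e^{t\Delta}\psi$ has $L^1$ norm at most $E(t)$. Moreover,
\[
E(t)\le\int_0^t\!\!\int\Big(2|\rho'-\rho|\,n+\rho'e^{s\Delta}|\psi|\Big)dx\,ds.
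\]
\end{lemma}

\begin{proof}
The bound for $\eta'-\eta$ is immediate, and the one for the nutrients is Duhamel's formula. We have $\rho'-\rho=\eta'-\eta+\Delta(w'-w)$. The Laplacian vanishes a.e.\ on $\{w'=w\}$, and elsewhere $(\rho'-\rho)\operatorname{sgn}(w'-w)=|\rho'-\rho|$. Kato's inequality gives $\|\rho'-\rho\|_1\le\|\eta'-\eta\|_1$.

Next, $(\partial_t-\Delta+\rho')(n'-n)=-(\rho'-\rho)n$. Hence $|n'-n|\le e^{t\Delta}|\psi|+z$, where $(\partial_t-\Delta+\rho')z=|\rho'-\rho|n$ and $z(0)=0$. Integrating this equation gives $\iint\rho'z\le\iint|\rho'-\rho|n$. The last claim follows from $|\rho'n'-\rho n|\le|\rho'-\rho|n+\rho'|n'-n|$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{The pressure estimate: Proof of Proposition~\ref{prop:pressure}}

\begin{proof}[Proof of \eqref{psup}]
Fix $t>0$ for which \eqref{peq} holds, and put $a(s)=e^{(1-\bar c)s}$. Let $w_a,N_a,\eta_a$ be the integrals over $(0,t)$ of $ap$, $an$, $a\rho n$. Let $T(x)$ be the time at which $x$ enters the patch, with $T=0$ on $\Omega_0$. Multiplying \eqref{model} by $a$ and integrating in time, we find that a.e.\ in $\Omega_t$
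\[
\Delta w_a=a(T)-\rho_0-\eta_a,\qquad D\Delta N_a=\eta_a+a(t)n(t)-n_0-\int_0^ta'n\,ds.
\]
Splitting the last integral at $T$ shows that it is at most $\bar c\,(a(T)-1)+(1-\bar c)\eta_a$. Therefore
\[
\Delta(\bar c\,w_a+DN_a)\ge a(t)n(t)-\bar c\rho_0\qquad\text{a.e. in }\Omega_t.
\]
By \eqref{peq}, the function $F=a(t)p(t)+\bar c\,w_a+DN_a$ satisfies $\int\nabla F\cdot\nabla\xi\le\int\rho_0\xi$ for all nonnegative $\xi\in H_t$.

Outside $\Omega_t$ we have $F=DN_a\le M:=D\bar c\,a(t)/(1-\bar c)$. Let $g$ solve $-\Delta g=\chi_{B_{R_0}}$ in $B_{R_0e^t}$ and vanish outside this ball, so that $0\le g\le CR_0^2(1+t)$. Then $\xi=(F-M-g)_+$ belongs to $H_t$, and testing with it gives $\xi=0$. Hence
\[
p(t)\le\frac{D\bar c}{1-\bar c}+CR_0^2(1+t)e^{-(1-\bar c)t},
\]
which implies \eqref{psup}.
\end{proof}

For the rest of this subsection we rescale to $D=1$ and restart at time $s$. Thus $p\le P:=1/(1-\bar c)$ and $n\le\bar c$ at all times, and the initial patch lies in $B_R$. We must show that $w\le C(\sqrt t+R)$. We first show that little nutrient is consumed where $w$ is large.

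\begin{lemma}\label{lem:cons}
In this setting, for all $x$ and all $\lambda>0$,
\begin{equation}\label{cons}
\int_0^\infty w(x,t)\,n(x,t)\,dt\le C,\qquad\int_{\{t:\,w(x,t)\ge\lambda\}}n(x,t)\,dt\le C\log(2+1/\lambda).
\end{equation}
\end{lemma}

\begin{proof}
\step1 We claim that $w(x,t)\le C_1\ell^2$, where $\ell$ is the distance from $x$ to $\{w(\cdot,t)=0\}$.

Assume that $\ell>0$ and put $r_j=2^{-j}\ell$. Let $s_j$ be the last time in $[0,t]$ at which $w$ vanishes somewhere in $\overline{B_{r_j}(x)}$, so that $t=s_0\ge s_1\ge\cdots$. Lemma~\ref{lem:elem}(a), applied at the vanishing point, gives
\[
\fint_{B_{r_j}(x)}\eta(s_j)\le C,\qquad\fint_{B_\ell(x)}w(t)\le C\ell^2.
\]
The ball $B_{r_{j+1}}(x)$ is covered by the tumor during $(s_{j+1},t]$. In this ball, $Z_j=N(s_j)-N(s_{j+1})$ therefore equals $\eta(s_j)-\eta(s_{j+1})$, and $\Delta Z_j\ge Z_j-1$. So $(Z_j-1)_+$ is subharmonic with bounded average, and $Z_j\le C$ in $B_{r_{j+2}}(x)$.

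Writing $\eta(t)=\eta(s_j)+\sum_{i<j}Z_i$ in $B_{r_{j+1}}(x)$, we obtain $\fint_{B_\sigma(x)}\eta(t)\le C\log(2\ell/\sigma)$ for $\sigma\le\ell$. Since $-\Delta w\le\eta$, formula \eqref{mean} gives
\[
w(x,t)\le\fint_{B_\ell(x)}w(t)+C\int_0^\ell\sigma\log(2\ell/\sigma)\,d\sigma\le C_1\ell^2.
\]

\step2 Suppose that $\lambda\le w(x,\cdot)\le2\lambda$ on $[\tau_1,\tau_2]$. We claim that
\[
\int_{\tau_1}^{\tau_2}n(x,t)\,dt\le Ce^{-\sqrt\lambda/C}.
\]
Summing over dyadic values of $\lambda$ then gives \eqref{cons}.

Choose $\tau_0$ with $w(x,\tau_0)=\lambda/2$. Then $\tau_1-\tau_0\ge\lambda/(2P)$. By Step 1, the ball $B_r(x)$ with $r=(\lambda/2C_1)^{1/2}$ is covered from time $\tau_0$ on. Let $a(t)=\min(1,e^{(t-\tau_1)/2})$ and $Z=\int_{\tau_0}^{\tau_2}an\,dt$. Since $a'\le a/2$,
\[
\Delta Z=\int_{\tau_0}^{\tau_2}a\,(\partial_tn+n)\,dt\ge\tfrac12Z-a(\tau_0)\qquad\text{in }B_r(x).
\]
So $Z-2a(\tau_0)$ is a subsolution of $\Delta-\frac12$. Its mean over $\partial B_\sigma(x)$ is at least $\omega(\sigma/\sqrt2)$ times its value at $x$, with $\omega$ as in the proof of Lemma~\ref{lem:elem}(b). Hence
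\[
Z(x)\le2e^{-\lambda/(4P)}+Ce^{-r/C}\fint_{B_r(x)}Z.
\]
By Lemma~\ref{lem:elem}(a), $\fint_{B_r(x)}Z\le\fint_{B_r(x)}\eta(\tau_2)\le C(1+\lambda/r^2)\le C$. This proves the claim.
\end{proof}

\begin{proof}[Proof of \eqref{wsup}]
Fix $x$ and $t$, and put $L=C_0(\sqrt t+R)$, with $C_0$ large.

\step1 We claim that $\{\rho(t)=0\}$ fills a fraction $\kappa=\kappa(d,\bar c)>0$ of every ball $B_L(y)$.

Take a cutoff $\chi_{B_{L/2}(y)}\le\zeta\le\chi_{B_L(y)}$ with $|\Delta\zeta|\le CL^{-2}$. By \eqref{int} and the bound $\Phi\le(P+1)t$,
\[
\int\zeta(1-\rho)=\int\zeta(1-n_0+n-\rho_0)-\int\Phi\Delta\zeta\ge(1-\bar c)|B_{L/2}|-|B_R|-CtL^{d-2}.
\]
The claim follows if $C_0$ is large.

It has two consequences for nonnegative $u\in H_t$. First, $\|u\|_{L^2(B_L(y))}\le CL\|\nabla u\|_{L^2(B_L(y))}$ for every $y$, and so $\|u\|_2\le CL\|\nabla u\|_2$. For $r<L$ we also compare the averages of $u$ on the dyadic balls between $B_r(x)$ and $B_L(x)$, by Poincar\'e's inequality. Altogether,
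\begin{equation}\label{poinc}
\fint_{B_r(x)}u\le Cr^{1-d/2}\big(1+\log_+(L/r)\big)\|\nabla u\|_2\qquad\text{for all }r>0.
\end{equation}
Second, if $u$ is subharmonic in $B_{r+L}(x)$, the mean value inequality gives
\begin{equation}\label{decay}
\sup_{B_r(x)}u\le(1-\kappa)\sup_{B_{r+L}(x)}u.
\end{equation}

\step2 We split the pressure according to the location of its source. For a ball or annulus $A$, let $p_A(\sigma)\in H_\sigma$ solve \eqref{peq} at time $\sigma$ with $n\chi_A$ in place of $n$. It is measurable in $\sigma$, because the orthogonal projections onto an increasing family of subspaces are strongly continuous outside a countable set of times.

Testing with negative parts gives $0\le p_A\le p$. Testing with $\zeta\min(p_A/\eps,1)$, for a test function $\zeta\ge0$ supported outside $\overline A$, and letting $\eps\to0$, shows that $p_A$ is subharmonic outside $\overline A$.

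Put $w_A(\sigma)=\int_0^\sigma p_A$. Since the patch expands, $w_A(\sigma)\in H_\sigma$, so it is an admissible test function for $p_A(\sigma)$. By \eqref{cons},
\begin{equation}\label{energy}
\frac12\|\nabla w_A(t)\|_2^2=\int_0^t\!\!\int\nabla w_A\cdot\nabla p_A=\int_0^t\!\!\int_Aw_A\,n\le\int_0^t\!\!\int_Aw\,n\le C|A|.
\end{equation}

\step3 Let $\eps<L$. Decompose $\R^d$ into $B_{4\eps}(x)$ and the annuli $A_r=B_{2r}(x)\setminus B_r(x)$, $r=2^j\eps$, $j\ge2$. Then $w(t)$ is the sum of the corresponding functions $w_A(t)$.

By \eqref{poinc} and \eqref{energy}, the central piece has average at most $C\eps(1+\log(L/\eps))$ on $B_\eps(x)$. The piece $w_{A_r}(t)$ is subharmonic in $B_r(x)$, so the same two estimates bound it by $Cr(1+\log_+(L/r))$ on $B_{r/2}(x)$. On $B_\eps(x)$, iteration of \eqref{decay} improves this bound by a factor $Ce^{-r/(CL)}$. Summing over $r$ gives $\fint_{B_\eps(x)}w(t)\le CL$. Now let $\eps\to0$ and undo the scaling.
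\end{proof}

\subsection{Small diffusion: Proof of Theorem~\ref{thm:small}}
Here constants may depend on $d,c,\Omega_0$, but not on $D$, which is small. Note that $t_0\le C\log(1/D)$.

\step1 Upper bound. In $\Omega_t$ we have $\Delta(\Phi-W)\ge n\ge0$, and outside $\Omega_t$ we have $\Phi-W\le DN\le cDt$. Hence
\begin{equation}\label{upper}
w\le\Phi\le W+cDt.
\end{equation}
Apply Lemma~\ref{lem:elem}(c) on $[0,t_0]$ with $K=\Omega^*$ and $\lambda=cDt_0$. Apply it again after $t_0$ with $K=\Omega_{t_0}$ and $\lambda=CD$, using \eqref{psup}. This gives
\begin{equation}\label{conf}
\operatorname{dist}(x,\Omega^*)\le C\sqrt D\,\big(t+\log^{3/2}(1/D)\big)\qquad\text{for }x\in\Omega_t.
\end{equation}

\step2 Lower bound. Let $1\le t\le D^{-1/2}$. By \eqref{conf}, $\int_0^t\!\int\rho n=|\Omega_t|-|\Omega_0|\le C$. So $\int\rho(s)n(s)\le C/t$ for some $s\le t$. At time $s$ we have $\Delta(W-\Phi)=1-\rho-n\ge-\rho n$ in $\Omega^*$, and $W-\Phi\le0$ outside $\Omega^*$. The Alexandrov--Bakelman--Pucci estimate gives $W-\Phi(s)\le Ct^{-1/d}$. Since $\Phi$ increases in time, this and \eqref{upper} yield
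\[
\|w(t)-W\|_\infty\le Ct^{-1/d}+cDt.
\]
Together with \eqref{conf}, this proves (i).

Use the last bound at time $D^{-1/4}$, and \eqref{wsup} afterwards. We obtain
\begin{equation}\label{wW}
\|w(t)-W\|_\infty\le CD^{1/(4d)}+CD\sqrt t\qquad\text{for }t\ge D^{-1/4}.
\end{equation}
If $\overline{B_r(x)}\subset\Omega^*$, this ball is covered at time $D^{-1/4}$ when $D$ is small. Lemma~\ref{lem:elem}(b) then shows that
\begin{equation}\label{Nzero}
DN(x,D^{-2})\to0\quad\text{as }D\to0,\qquad\text{for every }x\in\Omega^*.
\end{equation}
In particular, $\Phi(0,t)\le C$ for $t\le D^{-2}$.

\step3 Proof of (ii). Put $\chi_D(x,s)=\rho(x,s/D)$ and $\theta_D(x,s)=n(x,s/D)$. For a ball $B$ and $S>0$, Lemma~\ref{lem:elem}(a) and \eqref{wW} give
\[
\frac1D\int_0^S\!\!\int_B\chi_D\theta_D=\int_B\eta(S/D)\le C_{B,S}.
\]
So $\theta_D$ is bounded and $(\partial_s-\Delta)\theta_D$ is bounded in $L^1_{loc}$. Hence $\theta_D$ is precompact in $L^1_{loc}$, and every limit satisfies $\chi\theta=0$. By \eqref{int},
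\[
\chi_D+\theta_D=\rho_0+c+\Delta w(s/D)+\Delta\int_0^s\theta_D.
\]
For $s>0$, \eqref{wW} gives $w(s/D)\to W$. Since $\rho_0+c+\Delta W=\chi_{\Omega^*}+c(1-\chi_{\Omega^*})$, passing to the limit proves (ii).

\step4 Proof of (iii). The statement on the convex hull follows from Lemma~\ref{lem:elem}(d) and $\Phi(0,t)\le C$. Since the patch expands, it remains to find an integer $j$ such that $|B_j\setminus\Omega_t|\ge1/j$ at $t=1/(jD^2)$ for all $D\le j^{-2}$.

Suppose that there is none. Then there are $D_j\le j^{-2}$ such that the corresponding solutions, at the times $t_j=1/(jD_j^2)$, satisfy $\rho(t_j)\to1$ in $L^1_{loc}$. Note that $D_jt_j\to\infty$ and $D_j^2t_j\to0$. By \eqref{harnack}, a subsequence of $\Phi(t_j)$ converges locally uniformly to a function $\Phi_\infty$.

The nutrient is nonincreasing in time. This follows by comparing $n(\cdot,t+h)$ with $n(\cdot,t)$, since $n\le c=n_0$ and $\rho$ increases. Thus $n(t_j)\le\Phi(t_j)/(D_jt_j)\to0$ locally uniformly, and $\Delta\Phi_\infty=1-c-\rho_0$.

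By \eqref{wW}, $u=\Phi_\infty-W$ is the limit of $D_jN(t_j)$. So $u\ge0$, and $u=0$ in $\Omega^*$ by \eqref{Nzero}. Moreover,
\[
\Delta u=(1-c)\chi_{\R^d\setminus\Omega^*}.
\]
Since $\Delta u=0$ a.e.\ on $\{u=0\}$, this set equals $\Omega^*$ up to a null set. Hence $u/(1-c)$ is a global solution of the obstacle problem whose zero set has finite positive measure. So $\Omega^*$ is an ellipsoid up to a null set, a contradiction.\qed

\subsection{Generic fingering: Proof of Theorem~\ref{thm:generic}}
By scaling we may take $D=1$. If $n_0\le\bar c<1$, Proposition~\ref{prop:pressure}, its proof, and Lemma~\ref{lem:elem}(c) give
\begin{equation}\label{basic}
p\le C,\qquad w\le C\sqrt t,\qquad\Omega_t\subset B_{C(1+t)},
\end{equation}
with $C$ depending only on $d,\bar c,R_0$.

The nonnegative function $w(t_0+1)-w(t_0)$ is strictly superharmonic in $\Omega_0$, hence positive at the origin. By \eqref{cons}, $N(0,t)$ is bounded. So $\Phi(0,t)=o(t)$, and Lemma~\ref{lem:elem}(d) proves (i) for every $\varphi\in\mathcal U$.

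Property (ii) holds exactly outside the union of the sets
\[
\mathcal K_k=\{\varphi\in\mathcal U:\ \rho(t)=1\text{ a.e. in }B_{\sqrt t/k}\text{ for all }t\ge k\},\qquad k=1,2,\dots
\]
They are closed in $\mathcal U$, by Lemma~\ref{lem:stab} and Gronwall's inequality. By Baire's theorem, it suffices to show that each of them has empty interior.

Suppose that $\mathcal K_k$ has an interior point. The smooth functions that equal a positive multiple of $|x|^{-1/2}$ for large $|x|$ are dense in $X$. So we can fix such a function $\varphi$, and numbers $\sigma>0$ and $\bar c<1$, such that $\varphi+\psi\in\mathcal K_k$ and $c+\varphi+\psi\le\bar c$ whenever $\|\psi\|_X\le\sigma$. Until Step 6, $(\rho,p,n)$ is the solution for $\varphi$.

\step1 A solid core forces a third moment to vanish. Let
\[
G(x)=(x_1^3-3x_1x_2^2)\,g(|x|),\qquad\mu(t)=\int G\,(\rho(t)+n(t)-1),
\]
where $g$ is smooth, $g=0$ near $0$, and $g(r)=r^{-d-4}$ for $r\ge1$. Then $G$ is integrable and harmonic outside $B_1$. Moreover $\Delta G$ is a radial function times a spherical harmonic of degree $3$, so it is orthogonal to all polynomials of degree at most $2$. We claim that
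\begin{equation}\label{moment}
|\mu(4^j)|\le C4^{-j}\qquad\text{for }j\ge j_0.
\end{equation}
We also claim that this holds, with the same $C$ and $j_0$, for the solution associated with any $\varphi+\psi$, where $\psi\in C_c^\infty$ and $\|\psi\|_X\le\sigma$.

By the choice of $\varphi$, the equation $\Delta\Psi=1-\rho_0-n_0$ has a solution
\[
\Psi=\frac{1-c}{2d}|x|^2-b|x|^{3/2}+O(\log(2+|x|)),\qquad b>0.
\]
Put $a=1/(4k)$ and $B^j=B_{a2^j}$. For large $j$ and $s\ge4^j$, Lemma~\ref{lem:elem}(b), applied from time $s/2$, gives
\begin{equation}\label{core}
\rho(s)=1\quad\text{and}\quad n(s)\le e^{-\sqrt s/C}\qquad\text{in }B^j.
\end{equation}
Let $h_j$ be harmonic in $B^j$ and equal to $\Phi(4^j)-\Psi$ on the boundary. Since $\Delta(\Phi-\Psi)=\rho+n-1$, we have $|\Phi(4^j)-\Psi-h_j|\le e^{-2^j/C}$ in $B^j$. By \eqref{basic} and \eqref{core}, $|h_{j+1}-h_j|\le C2^j$ in $B^j$. Hence
\begin{equation}\label{hj}
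|\nabla^l(h_{j+1}-h_j)|\le C2^{j(1-l)}\qquad\text{in }B^{j-1},\quad l=0,1,2,3.
\end{equation}
As $h_i=O(4^i)$ in $B^i$, we have $\nabla^3h_i\to0$ locally as $i\to\infty$. Summing \eqref{hj} therefore gives $|\nabla^3h_j|\le C4^{-j}$ in $B^{j-1}$.

Since $|G|\le C|x|^{-d-1}$ and $\Phi-\Psi$ grows quadratically, we may integrate by parts to get $\mu=\int(\Phi-\Psi)\Delta G$. Taylor expansion of $h_j$ now proves \eqref{moment}. The growth of $\Psi$ was used only qualitatively, so the constants do not depend on $\psi$.

\step2 We claim that $N_\infty=\int_0^\infty n\,ds$ satisfies
\begin{equation}\label{Ninf}
N_\infty(x)=Q(x)-b|x|^{3/2}+O\big((1+|x|)\log(2+|x|)\big),
\end{equation}
where $Q$ is a positive definite quadratic form with $\Delta Q=1-c$.

By \eqref{hj}, $h_j(0)=O(2^j)$ and $\nabla h_j(0)=O(j)$, and $\nabla^2h_j(0)=A+O(2^{-j})$ for a trace-free matrix $A$. With the bound on $\nabla^3h_j$, this gives $h_j=\frac12x\cdot Ax+O(j2^j)$ in $B^{j-1}$. In the same ball, $N_\infty=\Phi(4^j)+O(2^j)$ by \eqref{basic} and \eqref{core}. Choosing $2^j$ comparable to $1+|x|$ gives \eqref{Ninf}. Since $N_\infty\ge0$ and $b>0$, the form $Q$ is positive definite.

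\step3 Let $V(x,t)=\int_t^\infty n(x,s)\,ds$, and let $\Omega_t^+$ be the set of points within distance $1$ of $\Omega_t$. We claim that
\begin{equation}\label{V}
V(\cdot,t)\le C\log(2+t)\ \text{ in }\Omega_t^+,\qquad\Omega_t^+\subset B_{C\sqrt{1+t}}.
\end{equation}

We may assume that $t\ge t_0+1$. Take $\lambda=(Ct)^{-2}$ and $K=\Omega_{t_0}\cup\{w(t)-w(t_0)>\lambda\}$. By Lemma~\ref{lem:elem}(c), $\Omega_t$ lies within distance $1$ of $K$. On $K$ we have $V(\cdot,t)\le C\log(2+t)$, by \eqref{cons} and the local boundedness of $N_\infty$.

Next, $\Delta V=\int_t^\infty\rho n\,ds-n(t)$. This has the form $\Delta V=qV+f$ with $0\le q\le1$ and $|f|\le1$. Harnack's inequality gives the first bound in \eqref{V}. Then $N_\infty\le t+C\log(2+t)$ in $\Omega_t^+$, and \eqref{Ninf} gives the second.

\step4 The solution is almost self-similar. Define
\[
Y(t)=Q-ct+\int_0^te^{(t-s)\Delta}\rho(s)\,ds,\qquad\mathcal E(x,t)=(1+|x|^2+2dt)^{3/4}.
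\]
Then $(\partial_t-\Delta)Y=\rho-1$ and $Y(0)=Q$. The function $\mathcal E$ is supercaloric, being a concave function of a caloric one. We claim that
\begin{equation}\label{Y}
|Y-V|\le C\mathcal E,\qquad|Y-Y^\lambda|\le C\mathcal E\quad\text{for }\lambda\ge1,
\end{equation}
where $Y^\lambda(x,t)=\lambda^{-2}Y(\lambda x,\lambda^2t)$.

By \eqref{int}, $z=Y-Q+\Phi$ solves $(\partial_t-\Delta)z=p+\rho_0+\varphi$ with $z(0)=0$. Since $e^{s\Delta}(\rho_0+|\varphi|)\le Cs^{-1/4}$, the terms $\rho_0+\varphi$ contribute $O(t^{3/4})$ to $z$. The pressure contributes
\[
e^{t\Delta}w(t)+\int_0^t\Delta e^{(t-s)\Delta}\big(w(s)-w(t)\big)\,ds=O\big(\sqrt t\log(2+t)\big),
\]
because $|w(s)-w(t)|\le C\min(t-s,\sqrt t)$ by \eqref{basic}. As $V-Y=N_\infty-Q+w-z$, the first bound in \eqref{Y} follows.

Combining it with \eqref{V}, we find $C_2$ such that $Y\ge-C_2\mathcal E$ everywhere and $Y\le C_2\mathcal E$ in $\Omega_t^+$. The same bounds hold for $Y^\lambda$ and the rescaled patch. Wherever $Y-Y^\lambda>2C_2\mathcal E$, we have $Y>C_2\mathcal E$, so $\rho=0$ and $(\partial_t-\Delta)(Y-Y^\lambda)\le0$. The difference $Y-Y^\lambda$ vanishes at $t=0$ and is bounded on bounded time intervals. The maximum principle gives $Y-Y^\lambda\le2C_2\mathcal E$. The reverse bound is proved in the same way.

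\step5 The tumor starves. We claim that
\begin{equation}\label{starve}
n(\cdot,t)\le C(1+t)^{-1/13}\qquad\text{in }\Omega_t^+.
\end{equation}

Let $t$ be large and $x\in\Omega_t^+$. Put $R=\sqrt t$ and $r=R^{5/6}$. By \eqref{V}, $\mathcal E(\cdot,t)\le CR^{3/2}\le Cr^2$ in $B_{2r}(x)$. Heat kernel bounds show that the oscillation of $\nabla Y(\cdot,t)$ on this ball is at most
\[
Cr+C\int_0^t\min(s^{-1/2},r/s)\,ds\le Cr\log R.
\]
Also $Y(x,t)\le Cr^2$, and $Y(\cdot,t)\ge-Cr^2$ on the ball. It follows that
\[
|\nabla Y(\cdot,t)|\le Cr\log R,\qquad|Y(\cdot,t)|\le Cr^2\log R\qquad\text{in }B_{2r}(x).
\]

Choose $\lambda^2=t/(t-r^2)$. For $y\in B_r(x)$ we have $|\lambda y-y|\le Cr^2/R\le r$. By \eqref{Y},
\begin{align*}
\int_{t-r^2}^tn(y,s)\,ds=V(y,t-r^2)-V(y,t)&\le\lambda^{-2}Y(\lambda y,t)-Y(y,t)+CR^{3/2}\\
&\le C\frac{r^3}R\log R+CR^{3/2}\le CR^{3/2}\log R.
\end{align*}
Since $n$ is subcaloric, $n(x,t)$ is at most a constant times its average over $B_r(x)\times(t-r^2,t)$. Thus $n(x,t)\le CR^{-1/6}\log R$, which gives \eqref{starve}.

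\step6 Conclusion. Fix $\psi_1\in C_c^\infty(\{1<|x|<2\})$ with $\int G\psi_1>0$. For $t=4^j$ large, set
\[
L=t^{39/40},\qquad\psi(x)=L^{-\gamma}\psi_1(x/L).
\]
Multiplying $\psi_1$ by a small constant, we have $\|\psi\|_X\le\sigma$ for all $j$. Primes will denote the solution for $\varphi+\psi$, and $E$ is as in Lemma~\ref{lem:stab}. We show that the perturbation has hardly been felt by time $t$.

Let $s_*$ be the largest time in $[0,t]$ with $E(s_*)\le t^{-5d}$, and let $s\le s_*$. At time $s$, the function $w'-w$ is supported in $B_{Ct}$. Its Laplacian is bounded by $Ct$ and has $L^1$ norm at most $2t^{-5d}$. The Alexandrov--Bakelman--Pucci estimate gives $|w'-w|\le Ct^{-3}$. Lemma~\ref{lem:elem}(c), applied to the perturbed solution with $K=\Omega_s$, then shows that $\Omega_s'\subset\Omega_s^+$.

The set $\Omega_s^+$ lies in $B_{C\sqrt t}\subset B_{L/2}$, and $\psi$ is supported outside $B_L$. So Lemma~\ref{lem:stab} and \eqref{starve} give
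\[
E(s)\le C\int_0^s(1+\tau)^{-1/13}E(\tau)\,d\tau+Ct^{1+d/2}e^{-L^2/(Ct)}.
\]
By Gronwall's inequality,
\[
E(s_*)\le Ct^{1+d/2}\exp\big(Ct^{12/13}-t^{19/20}/C\big).
\]
This is smaller than $t^{-5d}$ for large $t$, so $s_*=t$.

Moreover, $\int G\,(e^{t\Delta}\psi-\psi)=\int_0^t\!\int\Delta G\;e^{s\Delta}\psi=O(te^{-L^2/(Ct)})$. Lemma~\ref{lem:stab} and the homogeneity of $G$ outside $B_1$ now give
\[
\mu'(t)-\mu(t)=\int G\psi+O(t^{-5d})=L^{-1-\gamma}\int G\psi_1+O(t^{-5d}).
\]
By \eqref{moment}, the left side is $O(1/t)$. But $L^{1+\gamma}\le t^{1599/1600}$, so this is impossible for large $j$.\qed

\subsection{The round limit shape: Proof of Theorem~\ref{thm:round}}
By scaling, take $D=1$. Put $\beta=c-1$, $u=c-n\in[0,c]$ and $U=\int_0^tu\,ds\in[0,ct]$. Let $R(t)=\sup_{x\in\Omega_t}|x|$. This function is continuous, by the continuity of $w$ and Lemma~\ref{lem:elem}(c). By \eqref{int},
\begin{equation}\label{wU}
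\Delta(w-U)=\rho-\rho_0-u.
\end{equation}

\step1 We claim that $R(t)\le C\varrho(t)$ and $w\le C\varrho(t)^2$.

Let $\alpha=\beta/(2d)$. Let $B(t)$ be the ball centered at $0$ with volume $v(t)=Ae^{\beta t}(2-e^{-\alpha t})$, where $A$ is large, and let $\bar R(t)$ be its radius. Let $\bar u$ solve $(\partial_t-\Delta)\bar u=\chi_{B(t)}(c-\bar u)$ with $\bar u(0)=0$. Comparison with reflections shows that $\bar u$ is radially nonincreasing.

The integral $I=\int\bar u$ satisfies $I'=cv-I+\int_{\R^d\setminus B(t)}\bar u$. Since $\bar u\le c\int_0^te^{(t-s)\Delta}\chi_{B(s)}ds$, the last term is at most $Ct^{3/2}\bar R^{d-1}$. A direct computation gives
\[
c\int_0^te^{-(t-s)}v(s)\,ds\le v(t)\Big(1-\frac\alpha{2c}e^{-\alpha t}\Big).
\]
So for large $A$, the function $f=\chi_{B_{R_0}}+\bar u(t)$ satisfies $\int f\le v(t)(1-\frac\alpha{4c}e^{-\alpha t})$ for all $t$.

For $t>0$, let $R_1$ be the largest radius with $\fint_{B_{R_1}}f=1$. Then $R_1\le\bar R\,(1-e^{-\alpha t}/C)$. Let $\bar w$ be the radial solution of $\Delta\bar w=(1-f)\chi_{B_{R_1}}$ that vanishes outside $B_{R_1}$. Since $f$ is radially nonincreasing, $0\le\bar w\le CR_1^2$, and $\Delta\bar w\le1-f$ everywhere.

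Suppose that $R\le\bar R$ on $[0,t]$. Then $u\le\bar u$. By \eqref{wU}, $w-U-\bar w$ is subharmonic in $\Omega_t$, and it is nonpositive elsewhere. Hence $w\le\bar w+ct$. Apply Lemma~\ref{lem:elem}(c) from time $s=(t-h)_+$, with $K=\Omega_s\cup B_{R_1}$ and $\lambda=ct$. Since $v(t-h)\le e^{-\beta h}v(t)$, we get
\[
R(t)\le\bar R(t)\big(1-e^{-\alpha t}/C\big)+C\sqrt t<\bar R(t)
\]
if $A$ is large. By continuity, $R<\bar R$ at all times, and the claim follows.

\step2 The inner inclusion. From \eqref{wU} and $\rho n=c\rho-u+u(1-\rho)$ we obtain
\[
\partial_t\rho=\Delta(p+w-U)+\beta\rho+\rho_0+u(1-\rho).
\]
Therefore $\rho(t)=e^{\beta t}\nu_t+\Delta(F^+-F^-)$, where
\begin{gather*}
\nu_t=\rho_0+\int_0^te^{-\beta s}\big(\rho_0+u(1-\rho)\big)ds,\\
F^+=\int_0^te^{\beta(t-s)}(p+w)\,ds,\qquad F^-=\int_0^te^{\beta(t-s)}U\,ds.
\end{gather*}
The functions $\nu_t$ increase in $t$, and $\int\nu_t=e^{-\beta t}|\Omega_t|$ is bounded by Step 1. So they converge in $L^1$ to a function of mass $M>0$. Define $a$ by $|B_a|=M$. The function $F^+$ is nonnegative and vanishes outside $\Omega_t$. Since $\int u=|\Omega_t|-|\Omega_0|$, we have $\|F^-\|_1\le Ct\varrho^d$.

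Put $F_t(y)=\varrho^{-2}(F^+-F^-)(\varrho y)$. Its negative part tends to $0$ in $L^1$, and its positive part is supported in a fixed ball. Its Laplacian $\rho(\varrho y,t)-\varrho^d\nu_t(\varrho y)$ is bounded in $L^1$ and is at most $1$. So $F_t$ is precompact in $L^1_{loc}$ as $t\to\infty$, and every limit $F$ satisfies $F\ge0$ and $\Delta F\le1-M\delta_0$.

Let $F_*$ be the radial solution of $\Delta F_*=\chi_{B_a}-M\delta_0$ that vanishes outside $B_a$. It is positive in $B_a$, and $F\ge F_*$ by the maximum principle. Since $F_t(y)\ge\fint_{B_r(y)}F_t-Cr^2$ for every $r$, we conclude that $F_t>0$ in $B_{a-\eps}$ for large $t$. Hence $B_{(a-\eps)\varrho}\subset\Omega_t$. As $|\Omega_t|=(M+o(1))\varrho^d$, it also follows that $|\Omega_t\setminus B_{a\varrho}|=o(\varrho^d)$.

\step3 The outer inclusion. By \eqref{wU}, $\Delta(w-U)\ge-c$. Let $|x|\ge(a+\eps)\varrho$ and $0<r<\eps$. Steps 1 and 2 give
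\[
w(x,t)\le ct+\fint_{B_{r\varrho}(x)}w+Cr^2\varrho^2\le\big(Cr^2+o(1)\big)\varrho^2.
\]
So $w=o(\varrho^2)$ uniformly outside $B_{(a+\eps)\varrho}$. By Lemma~\ref{lem:elem}(c),
\[
R(t)\le\max\big(R(t-h),(a+\eps)\varrho(t)\big)+o(\varrho(t)).
\]
The finite number $\ell=\limsup_{t\to\infty}R/\varrho$ therefore satisfies $\ell\le\max(e^{-\beta h/d}\ell,\,a+\eps)$. Hence $\ell\le a+\eps$ for every $\eps>0$.\qed

\end{document}
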